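\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,mathrsfs}
\newtheorem{lemm}{Lemma}[section]
\newtheorem{theo}[lemm]{Theorem}
\newtheorem{coro}[lemm]{Corollary}
\newtheorem{prop}[lemm]{Proposition}
\def\C{\mathbf C}\def\Z{\mathbf Z}\def\Q{\mathbf Q}\def\P{\mathbf P}
\def\cO{\mathscr O}\def\cE{\mathscr E}\def\cF{\mathscr F}\def\cG{\mathscr G}
\def\cQ{\mathscr Q}\def\cX{\mathscr X}\def\cL{\mathscr L}\def\fm{\mathfrak m}
\def\Gm{\mathbb G_{\mathrm m}}\def\D{\mathrm D}\def\Lag{\mathrm{Lag}}
\def\stM{\overline{\mathfrak M}}\def\spM{\overline{\mathbf M}}\def\gq{/\!\!/}
\def\bw#1{{\textstyle\bigwedge^{#1}}}
\DeclareMathOperator{\vol}{vol}\DeclareMathOperator{\ld}{ld}
\DeclareMathOperator{\Gr}{Gr}\DeclareMathOperator{\LGr}{LGr}
\DeclareMathOperator{\GL}{GL}\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PGL}{PGL}\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\Sym}{Sym}
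\DeclareMathOperator{\Spec}{Spec}\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\wt}{wt}\DeclareMathOperator{\dv}{div}

\begin{document}
\title{K-moduli of Gushel--Mukai varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We identify the K-moduli space of Gushel--Mukai varieties of dimension $n\in\{4,5,6\}$ (normalized when $n=4$) with the GIT quotient of the projective variety of Lagrangian data for the linearization $\cO(5,4n-8)$. A possibly singular Gushel--Mukai variety of such a dimension is K-semistable exactly when its Lagrangian data set is semistable. The proof rests on a local result: a klt singularity of dimension $d\ge4$ whose normalized volume exceeds $(d-2)d^{d-1}$ is smooth or a hypersurface double point.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

We work over $\C$. Let $V_5$ and $W$ be vector spaces of dimensions $5$ and $n+5$. A linear map $\mu\colon W\to\bw2V_5$ and a quadratic form $q$ on $W$ define a scheme
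\begin{equation}\label{gm}
X_{\mu,q}=\{[w]\in\P(W)\mid \mu(w)\wedge\mu(w)=0,\ q(w)=0\}.
\end{equation}
When it is integral of dimension $n$, it is called a {\sf Gushel--Mukai (GM) variety}. Its hyperplane class $L$ satisfies $L^n=10$ and $-K=(n-2)L$. Smooth GM varieties exist for $n\le6$.

Debarre and Kuznetsov attached to a GM variety a {\sf Lagrangian data set}: a Lagrangian subspace $A\subset\bw3V_6$ and a hyperplane $V_5\subset V_6$, where $V_6$ is the space of quadrics through the variety (\cite{DK1}). In \cite[Theorem~5.15]{DK2}, they proved that the coarse moduli space $\mathbf M^{\rm GM}_n$ of smooth GM varieties is the quotient by $\PGL(V_6)$ of an open subset of the projective variety
\[
\Lag_n=\{(A,V_5)\in\LGr(\bw3V_6)\times\P(V_6^\vee)\mid \dim(A\cap\bw3V_5)\ge5-n\}.
\]
Thus $\Lag_5=\Lag_6$ is the whole product and $\Lag_4$ is the universal dual EPW sextic. They used the linearization $\cO(2m,6)$ with $m\gg0$. Their description does not say which varieties should be added at the boundary.

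The theory of K-stability provides a canonical projective moduli space of Fano varieties, but no description of its points. Let $\spM_n$ be the normalization of the component that contains the general GM variety of dimension $n$; this variety is K-stable by a theorem of Liu and Wang (\cite{LW}). Our main result, Theorem~\ref{main}, is an isomorphism
\[
\spM_n\simeq\Lag_n\gq_{\cO(5,\,4n-8)}\PGL(V_6)\qquad\text{for }n\in\{4,5,6\},
\]
together with the equivalence between the K-semistability of \eqref{gm} and the semistability of its Lagrangian data set. For $n\in\{5,6\}$, no normalization is needed, and we obtain a smooth connected component of the K-moduli stack as a global quotient. For $n=4$, every point of $\spM_4$ is still represented by a GM variety. The K-polystable representative is itself a GM variety outside a subset of dimension at most~1, where it can only be one of the explicit fourfolds \eqref{trig}.

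The strategy goes back to the treatment of quartic del Pezzo varieties and of cubic threefolds and fourfolds (\cite{SS,LiuXu,Liu2}): bound the singularities of a K-semistable limit $X$ by their volumes, then show that $L$ remains Cartier on $X$. If $L$ is not Cartier at a point, its local cyclic cover has volume density at least $0.512$, $0.625$, or $0.696$, for $n=4$, $5$, or $6$. The first two numbers are smaller than the density of an ordinary double point, so the gap theorem announced in \cite{OAI} does not suffice. We do not use it.

Instead, we prove in Section~\ref{sec2} that a klt singularity of dimension $d\ge4$ and density greater than $(d-2)/d$ is a hypersurface singularity (Theorem~\ref{local}). The quotient $\C^4/\pm1$ shows that this is sharp for $d=4$. The corresponding bound for Gorenstein threefolds is due to Liu (\cite{Liu3}). As in \cite{LZ,OAI}, we compare the canonical weight of a cone with the orders of its stabilizers; see also \cite{Han} for an inequality between volumes and minimal log discrepancies. The new ingredient is a nonvanishing lemma, obtained by summing the Hilbert function against a function whose Fourier transform has compact support.

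In Section~\ref{sec3}, we classify the K-semistable limits. In Section~\ref{sec4}, we express the CM line bundle in terms of Lagrangian data. These data do not carry a flat family of varieties, so in Section~\ref{sec5}, we compare the two moduli spaces through their section rings. In Section~\ref{sec6}, we check that $\spM_n$ contains $\mathbf M_n^{\rm GM}$ as an open subset.

We do not treat $n=3$, where the volume is too small for our method. Smooth GM threefolds are K-stable by \cite{AZ}.

\section{Preliminaries on volumes and singularities}\label{sec2}

\subsection{Volumes}
We write $\ld(v)$ for the log discrepancy of a valuation $v$. The {\sf density} of a klt singularity $(X,x)$ of dimension $d$ is
\[
\theta(X,x)=d^{-d}\inf_v\ \ld(v)^d\vol(v),
\]
where $v$ runs over the valuations centered at $x$. We use the following facts.

\smallskip\noindent(V1) The density is at most 1 (\cite{LiuXu}) and depends only on the completed local ring (\cite{Liu2}). The minimizing valuation is unique up to scaling. A Galois cover of degree $e$, \'etale in codimension 1 and with one point over $x$, multiplies the density by $e$ (\cite{XZ1}).

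\smallskip\noindent(V2) The germ $(X,x)$ degenerates flatly to an affine klt variety $(C,o)$ of the same density, with an action of a torus $T$ whose only closed orbit is $o$. The density of $C$ is computed by the weight valuation of a real cocharacter $\xi$ of $T$, positive on all nonconstant eigenfunctions (\cite{LiXu,XZ2}).

\smallskip\noindent(V3) If $X=\{f=0\}\subset\C^{d+1}$ and the variables have weights $w_i>0$, then $d^d\theta\le(\sum w_i-\wt f)^d\,\wt f/\prod w_i$. This follows from inversion of adjunction and the description of the normalized volume by ideals in \cite{Liu1}. In particular, let $k\ge2$, give weight 1 to $k+1$ variables and weight $(k-1)/k$ to the others. If $\wt f=2$, then
\begin{equation}\label{pk}
\theta\le p_k:=2(1-1/k)^k.
\end{equation}

\smallskip
Let now $X$ be a klt Fano variety of dimension $n$ with $-K_X\sim_\Q rL$. For a divisorial valuation $v$, set $S_L(v)=\frac1{L^n}\int_0^\infty\vol(L-tv)\,dt$. This is the limit of the average of $v/m$ on a basis of $H^0(X,mL)$ adapted to $v$. We refer to \cite{Xu} for the next facts.

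\smallskip\noindent(K1) If $X$ is K-semistable, then $rS_L(v)\le\ld(v)$. If $X$ is K-polystable and equality holds, $v$ is induced by a one-parameter subgroup of $\Aut(X)$ (\cite[Theorem~4.1]{BX}).

\smallskip\noindent(K2) If $X$ is K-semistable, then $(-K_X)^n\le(n+1)^n\theta(X,x)$ for all $x$ (\cite{Liu1}).

\smallskip\noindent(K3) K-semistability is open. K-semistable Fano varieties of fixed dimension and volume form a stack of finite type with a projective good moduli space, to which a power of the CM line bundle descends as an ample line bundle.

\smallskip
The next lemma is a variant of convexity arguments in \cite{Fu,AZ}.

\begin{lemm}\label{convex}
Assume that $v$ is centered at a closed point and that $v(D)\ge\tau$ for some effective $D\sim_\Q L$. Define $\epsilon>0$ by $\epsilon^{n-1}\tau\vol(v)=L^n$. If $\epsilon<\tau$, then
\[
S_L(v)\ge\frac{\tau+(n-1)\epsilon}{n+1}.
\]
\end{lemm}

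\begin{proof}
Write $-\frac d{dt}\vol(L-tv)=n\vol(v)g(t)^{n-1}$. By the Brunn--Minkowski inequality for restricted volumes, $g$ is concave on the interval where $\vol(L-tv)>0$ (\cite[proof of Proposition~2.1]{Fu}). This interval contains $(0,\tau)$. Since $L^n-\vol(L-tv)\le\vol(v)t^n$, concavity gives $g(t)\le t$.

Let $g_0$ be the piecewise linear function supported on $[0,\tau]$ whose graph has vertices $(0,0)$, $(\epsilon,\epsilon)$, $(\tau,0)$. The difference $g-g_0$ is nonpositive on $(0,\epsilon]$, concave on $[\epsilon,\tau)$ with nonnegative limit at $\tau$, and nonnegative afterwards. It is therefore first nonpositive and then nonnegative. As $g^{n-1}$ and $g_0^{n-1}$ have the same integral, the barycenter $S_L(v)$ of the first is at least the barycenter of the second, which is the stated bound.
\end{proof}

\subsection{A nonvanishing lemma}
A {\sf cone} is the spectrum of a finitely generated graded domain $B=\bigoplus_{j\ge0}B_j$ with $B_0=\C$. We denote its vertex by $o$ and the ideal of $o$ by $\fm$. Its {\sf stabilizers} are those of the action of $\Gm$ on the complement of $o$.

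\begin{lemm}\label{nv}
Let $\Spec B$ be a Cohen--Macaulay cone of dimension $e\ge1$, and let $\kappa$ be a real number greater than the orders of all its stabilizers. Assume that $H^e_\fm(B)_j=0$ whenever $j>-(e-1)\kappa$ and $j\notin\kappa\Z$. Then $B_j\ne0$ for some $j$ with $0<j<\kappa$.
\end{lemm}

\begin{proof}
By \cite[Theorem~4.4.3]{BH}, we have, for all $j\in\Z$,
\[
\chi(j):=\dim B_j+(-1)^{e-1}\dim H^e_\fm(B)_j=\sum_\zeta P_\zeta(j)\zeta^j,
\]
where the $P_\zeta$ are polynomials of degree less than $e$ and $\zeta^{-1}$ runs over the poles of the Hilbert series of $B$.

Each such root of unity $\zeta$ lies in a stabilizer, hence has order less than $\kappa$. Indeed, assume that $\zeta$ fixes only $o$. For each homogeneous prime $\mathfrak p\ne\fm$, there is a homogeneous $f\notin\mathfrak p$ with $\zeta^{\deg f}\ne1$. The Hilbert series of $B/\mathfrak p$ is that of $B/(\mathfrak p,f)$ divided by $1-t^{\deg f}$. By prime filtrations and induction on the dimension, no finite graded $B$-module has a pole at $\zeta^{-1}$.

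Consider the entire function (of the kind used in the Beurling--Selberg extremal problems)
\[
\varphi(x)=\frac{\sin^2(\pi x/\kappa)}{\prod_{k=-1}^{e-1}(x+k\kappa)}.
\]
Each $\psi=\varphi P_\zeta$ has exponential type at most $2\pi/\kappa$, is $O(x^{-2})$ on the real line, and vanishes on $\kappa\Z$. By the Paley--Wiener theorem, the continuous function $\widehat\psi(s)=\int\psi(x)e^{-2\pi isx}dx$ vanishes for $|s|\ge1/\kappa$. Poisson summation over $\kappa\Z$ gives $\widehat\psi(0)=0$. If $\zeta=e^{2\pi is}$, every element of $\Z-s$ is zero or has absolute value greater than $1/\kappa$. Poisson summation over $\Z$ therefore gives $\sum_j\psi(j)\zeta^j=\sum_l\widehat\psi(l-s)=0$. Hence
\begin{equation}\label{poisson}
\sum_{j\in\Z}\varphi(j)\chi(j)=0.
\end{equation}

Assume that $B_j=0$ for $0<j<\kappa$. The terms of \eqref{poisson} with $j\in\kappa\Z$ or $-(e-1)\kappa<j<\kappa$ vanish. For $j<-(e-1)\kappa$, both factors have sign $(-1)^{e-1}$ or vanish. The remaining terms are positive multiples of $\dim B_j$. All terms are thus zero, and $B_j=0$ for every $j\notin\kappa\Z$. The greatest common divisor of the degrees occurring in $B$ is then at least $\kappa$. This is absurd, since it is the order of the generic stabilizer.
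\end{proof}

\subsection{Cones with small stabilizers}
Let $C=\Spec R$ be a Gorenstein klt cone of dimension $d$, with $\omega_R\simeq R(-\iota)$. We may divide the degrees by their greatest common divisor. For $\Delta=\sum c_i\dv(f_i)$, with $f_i\in\fm$ homogeneous and $c_i\in\Q_{>0}$, we set
\[
|\Delta|=\sum c_i,\qquad\deg\Delta=\sum c_i\deg f_i.
\]
Assume that $(C,\Delta)$ is lc but not klt. All its lc centers contain $o$, so there is a smallest one, $Z(\Delta)$. It is normal and Cohen--Macaulay (\cite{Ka}).

\begin{lemm}\label{center}
Let $I$ be the ideal of $Z(\Delta)$ and let $e$ be its dimension. If $e=0$, then $\deg\Delta=\iota$. If $e>0$, then $H^e_\fm(R/I)_j=0$ for $j>\deg\Delta-\iota$.
\end{lemm}

\begin{proof}
Let $C'\to C$ be the weighted blow up of $o$, with exceptional divisor $E$, and let $\Delta'$ be the strict transform of $\Delta$. The pair $(C',\Delta'+E)$ is lc: locally, it is a finite quotient of the product of $(\C,0)$ with a slice of $(C\smallsetminus o,\Delta)$. The log discrepancy of $E$ for $(C,\Delta)$ is $\iota-\deg\Delta$. If it is positive, $o$ is therefore not an lc center.

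Assume $e>0$. For small rational $\epsilon>0$, let $\eta$ be the lc threshold of $I$ for $(C,(1-\epsilon)\Delta)$. Computing on a fixed equivariant log resolution, we see that $\eta=O(\epsilon)$ and that the multiplier ideal of $(1-\epsilon)\Delta+\eta I$ is $I$. The proper Deligne--Mumford stack $[(C\smallsetminus o)/\Gm]$ has canonical bundle $\cO(-\iota)$. Nadel vanishing on this stack (that is, Kawamata--Viehweg vanishing on the projective quotient by $\Gm$ of the resolution of $C\smallsetminus o$) gives
\[
H^e(C\smallsetminus o,I)_j=0\qquad\text{for }j+\iota>\deg\Delta+O(\epsilon).
\]
Since $R$ is Cohen--Macaulay and $e<d$, the module $H^e_\fm(R/I)$ embeds in $H^{e+1}_\fm(I)=H^e(C\smallsetminus o,I)$.
\end{proof}

\begin{prop}\label{cone}
If $d\ge2$ and $\iota>(d-2)m$ for the order $m$ of every stabilizer, then $(C,o)$ is smooth or a hypersurface double point.
\end{prop}

\begin{proof}
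We use induction on $d$. Gorenstein klt surfaces have Du Val singularities, so we assume $d\ge3$ and set $\kappa=\iota/(d-2)$. Call a nonzero homogeneous function {\sf small} if its degree lies in $(0,\kappa)$.

Small functions exist. Otherwise, since $H^d_\fm(R)_j$ is dual to $R_{-j-\iota}$, it would vanish except for $j=-(d-2)\kappa$ or $j\le-(d-1)\kappa$, contradicting Lemma~\ref{nv}. If $R/(f)$ is klt for some small $f$, the induction hypothesis applies to it, because $\iota-\deg f>(d-3)\kappa$, and the conclusion for $R$ follows. We assume that there is no such $f$.

\emph{Step 1. There is a combination $\Delta$ of divisors of small functions, lc and not klt, with}
\begin{equation}\label{defect}
|\Delta|+\dim Z(\Delta)\le d-1.
\end{equation}
For a small $f$, let $c(f)\le1$ be its lc threshold. If $Z(c(f)\dv(f))$ has codimension at least 2 for some $f$, we are done. Otherwise, it is always a divisor $Z_f$, which is then the only lc center and has multiplicity $1/c(f)$ in $\dv(f)$. If $c(f)=1$, the pair $(C,\dv(f))$ is plt and $R/(f)$ is klt, which we excluded. Thus $c(f)\le1/2$ for all small $f$.

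Take $f$ of least degree. A homogeneous section $h\ne0$ of $\cO_C(Z_f)$ has nonnegative degree, since $hf$ is regular and vanishes on $Z_f$. The module $\omega_{Z_f}=(\cO_C(Z_f)/\cO_C)(-\iota)$ therefore lives in degrees at least $\iota=(d-2)\kappa$. By local duality and Lemma~\ref{nv}, some small function $g$ does not vanish on $Z_f$. Let $c'\le c(g)$ be maximal such that $\Delta=c(f)\dv(f)+c'\dv(g)$ is lc. Then $|\Delta|\le1$ and $Z(\Delta)\subset Z_f\cap\dv(g)$, so \eqref{defect} holds.

\emph{Step 2.} Assume that \eqref{defect} holds with $e=\dim Z(\Delta)>0$. Then
\[
\iota-\deg\Delta\ge(d-2-|\Delta|)\kappa\ge(e-1)\kappa.
\]
By Lemmas~\ref{center} and~\ref{nv}, some small function does not vanish on $Z(\Delta)$. Add its divisor to $\Delta$ with the largest coefficient that keeps the pair lc. This increases $|\Delta|$ by at most 1 and decreases $e$, so \eqref{defect} is preserved.

We eventually reach $Z(\Delta)=\{o\}$. Then $\kappa|\Delta|>\deg\Delta=\iota$, so the lc threshold of $\fm$ is at least $|\Delta|>d-2$. By Bertini and adjunction, $d-2$ general elements of $\fm$ cut out a Gorenstein klt surface germ. Its embedding dimension is at most 3 and its multiplicity is at most 2, which proves the proposition.
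\end{proof}

\subsection{Singularities of large volume}
Let $C=\Spec R$, $T$, and $\xi$ be as in (V2). We normalize $\xi$ by $\ld(\xi)=d$, so that $\theta=\vol(\xi)$. If $O$ is a one-dimensional $T$-orbit, the weights of $\C[O]$ form a cyclic group; let $\chi_O$ be its generator positive on $\xi$. The following is a local form of the argument that proves (K2).

\begin{lemm}\label{orbit}
We have $b:=\langle\chi_O,\xi\rangle\le1/\theta$.
\end{lemm}

\begin{proof}
A slice transverse to $O$, stable under the stabilizer, is klt of dimension $d-1$. Its minimizing valuation is invariant by uniqueness. It therefore induces a $T$-invariant valuation $w$ on $C$, centered at the generic point $\mathfrak p$ of $O$. By (V1), we can scale $w$ so that $\ld(w)=d-1$ and the colength $\ell(s)$ of the ideal $\mathfrak a_s=\{w\ge s\}$ in $R_{\mathfrak p}$ is at most $(1+o(1))s^{d-1}/(d-1)!$.

Choose a basis of $R$ consisting of eigenfunctions and adapted to $w$. About $\theta N^d/d!$ of its elements have $\xi$-weight at most $N$. The distribution of the ratio $w/\xi$ on these elements converges to a compactly supported probability measure $\nu$. For $t\ge0$, the valuation equal to $\xi+tw$ on eigenfunctions has log discrepancy $d+t(d-1)$ and volume $\theta\int(1+tu)^{-d}d\nu(u)$ (see \cite[Section~3]{LiXu}). Its normalized volume is minimal at $t=0$, so
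\[
\int u\,d\nu\le(d-1)/d.
\]

The module $R/\mathfrak a_s$ embeds in its homogeneous localization at $\mathfrak p$, which is filtered by $\ell(s)$ shifted copies of $\C[O]$. At most $\ell(s)(l/b+1)$ of its $\xi$-weights thus lie in any interval of length $l$. Subdividing $[0,N]$ and passing to the limit, we get $\nu([0,u))\le u^{d-1}/(b\theta)$. Therefore $\int u\,d\nu\ge\frac{d-1}d(b\theta)^{1/(d-1)}$, and $b\theta\le1$.
\end{proof}

\begin{theo}\label{local}
A klt singularity of dimension $d\ge4$ and density $\theta>(d-2)/d$ is smooth or a hypersurface double point.
\end{theo}

\begin{proof}
The conclusion is preserved by deformations, so it is enough to prove it for the cone $C$ of (V2). As $\theta>1/2$, the index-one cover of $C$ is trivial by (V1), and $C$ is Gorenstein.

Only finitely many characters $\chi_O$ occur, and Lemma~\ref{orbit} gives $\ld(\xi)>(d-2)\langle\chi_O,\xi\rangle$ for all of them. The left side is the weight of a generator of $\omega_C$, hence is linear in $\xi$. The same inequalities therefore hold for an integral cocharacter $\xi'$ on a nearby ray, which we use to grade $R$. The $T$-orbit closure of any point other than $o$ contains some $O$, so its stabilizer in $\Gm$ has order at most $\langle\chi_O,\xi'\rangle$. Proposition~\ref{cone} applies.
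\end{proof}

\section{K-semistable limits of GM varieties}\label{sec3}

From now on, $n\in\{4,5,6\}$ and $r=n-2$. Let $\stM_n$ be the normalization of the closure, in the K-moduli stack, of the locus of smooth K-semistable GM varieties of dimension $n$. Its good moduli space $\spM_n$ is a normal projective variety. By \cite[Corollary~1.2]{LW}, it is birational to $\mathbf M_n^{\rm GM}$, which has dimension 24 or 25.

Let $X$ be a point of $\stM_n$. It is the central fiber of a $\Q$-Gorenstein family $\cX\to B$ over a smooth curve germ, whose other fibers are smooth GM varieties. After a base change, their hyperplane classes extend to a Weil divisor $\cL$ with $-K_\cX\sim r\cL$. Let $L$ be its restriction to $X$. The sheaves $\cO_\cX(m\cL)$ are Cohen--Macaulay (\cite[Corollary~5.25]{KM}), hence restrict to $\cO_X(mL)$. With Kawamata--Viehweg vanishing, we obtain
\[
-K_X\sim rL,\qquad L^n=10,\qquad h^0(X,L)=n+5.
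\]

\subsection{The polarization}

\begin{theo}\label{cartier}
The divisor $L$ is Cartier.
\end{theo}

\begin{proof}
Assume that the locus $\Sigma$ where $L$ is not Cartier is nonempty.

\emph{Step 1. Local form along $\Sigma$.}
Let $e\ge2$ be the index of $L$ at a point of $\Sigma$. It is also the index of $\cL$. Let $\widetilde\cX$ be the corresponding local cyclic cover of $\cX$, with central fiber $\widetilde X$. By (K2) and (V1), the density of $\widetilde X$ is at least $e\theta_n$, where $\theta_n=10r^n/(n+1)^n$. We have
\[
2\theta_4=0.512,\qquad2\theta_5=0.625,\qquad2\theta_6>0.696.
\]
In each case $2\theta_n>(n-2)/n$, so Theorem~\ref{local} applies to $\widetilde X$.

Analytically, $\widetilde\cX$ is thus a hypersurface $\{\Phi(x,y,t)=0\}$ in $\C^{n+1}\times B$. Here the cyclic group acts diagonally, the $y_j$ are the invariant coordinates, the $x_i$ are the $k+1$ others, and $\Phi$ is an eigenfunction. The action on $\widetilde\cX$ is free where $t\ne0$. Hence $\Phi(0,y,t)$ vanishes at the origin and has no zero with $t\ne0$. It follows that $\Phi$ is invariant and that $\Phi(0,y,0)=0$. The equation $f=\Phi(x,y,0)$ of $\widetilde X$ therefore lies in $(x)^2$. It has multiplicity exactly 2, and $k\ge2$ since $\widetilde X$ is normal.

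By \eqref{pk}, we have $e\theta_n\le p_k$. The $p_k$ increase, with $p_2=1/2$, $p_3=16/27$, and $p_6<0.67$. Hence $e=2$, $n\le5$, and $k\in\{n-1,n\}$. Moreover, $K_X\sim-rL$ is Cartier at our point if and only if $n$ is even, and also if and only if the residue form of $\widetilde X$ is invariant, that is, $k+1$ is even. Thus $k=n-1$.

Consequently, $\Sigma$ is a smooth curve, and near each of its points
\[
X=\{q_y(x_1,\dots,x_n)+(\text{terms of order}\ge4\text{ in }x)=0\}/(x\mapsto-x),
\]
where $y$ is a coordinate on $\Sigma$ and $q_y$ is a nonzero quadratic form. Sections of $L$ are odd functions of $x$. The form $q_y$ is nondegenerate for general $y$. Otherwise, near a general point, we could make it independent of $x_n$, and \eqref{pk} would give $2\theta_n\le p_{n-2}$, which is false.

We replace $\Sigma$ by a component and fix a general point of it. For rational $s>0$, the weights $v(x_i)=1$, $v(y)=s$ define a divisorial valuation on $X$ with
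\[
\ld(v)=r+s,\qquad\vol(v)=1/s.
\]

\emph{Step 2. The case $n=5$.}
Take $s=3/4$. As $h^0(L)=10$, some nonzero section contains none of the five monomials $x_i$, so its value is at least $\tau=7/4$. In Lemma~\ref{convex}, we have $\epsilon^4=30/7>(23/16)^4$. Hence $S_L(v)>5/4=\ld(v)/3$, contradicting (K1).

\emph{Step 3. The case $n=4$.}
Take $s=2/3$. If a nonzero section of $L$ has value at least $\tau=3$, then $\epsilon^3=20/9>(1.3)^3$ and $S_L(v)>1.38>\ld(v)/2$, again contradicting (K1). We assume that there is no such section.

The sheaf $\cE=\cO_X(L)\otimes\cO_\Sigma$ is locally free with basis $x_1,\dots,x_4$. The kernel of the multiplication $\Sym^2\cE\to(I_\Sigma/I_\Sigma^2)(2L)$ is the line subbundle $\cQ$ spanned by $q_y$. The residue form $dy\wedge dx_1\wedge\dots\wedge dx_4/df$ identifies $\omega_\Sigma\otimes\det\cE\otimes\cQ^{-1}$ with the trivial bundle $\omega_X(2L)|_\Sigma$. Together with $\det q_y\not\equiv0$, this gives
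\[
\deg\cE-2\le\deg\cQ\le\tfrac12\deg\cE,\qquad\text{hence}\quad\deg\cE\le4.
\]

By our assumption, no nonzero section of $L$ gives a section of $\cE$ divisible by $y^3$. So $H^0(X,L)$ is a 9-dimensional space of sections of $\cE$, and a subbundle of rank $\rho$ contains at most $3\rho$ independent ones among them. Let $\cF$ be the subbundle that they generically generate. A generically generated bundle on a curve satisfies $h^0\le\deg+\operatorname{rank}$. Hence $\cF\ne\cE$, the rank of $\cF$ is 3, and $\deg\cF\ge6$.

Set $\cG=\cE/\cF$. We have $\deg\cQ\ge\deg\cF+\deg\cG-2>2\deg\cG$, so the map $\cQ\to\cG^{\otimes2}$ is zero. The induced map $\cQ\to\cF\otimes\cG$ is nonzero, because $q_y$ is generically nondegenerate. Thus $\cF$ has a line subbundle of degree at least $\deg\cF-2$. The quotient is generically generated, of rank 2 and degree at most 2, so it has at most 4 independent sections. We obtain $9\le3+4$, a contradiction.
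\end{proof}

\subsection{The projective model}

\begin{lemm}\label{pencil}
Let $F$ be a component of a general fiber of a dominant map $X\dashrightarrow\P^1$. Then $L^{n-1}F\ge5r/n$. The inequality is strict if $n=5$ and $L-F$ is effective.
\end{lemm}

\begin{proof}
On a resolution of the map, $F$ has trivial normal bundle. Restricting sections repeatedly to it gives $\vol(L-tF)\ge10-ntL^{n-1}F$. Hence $S_L(F)\ge5/(nL^{n-1}F)$, and (K1) gives the inequality. In case of equality, $\vol(L-tF)$ vanishes at $t=2/r$, which is impossible if $r=3$ and $L-F$ is effective.
\end{proof}

\begin{theo}\label{classif}
The divisor $L$ embeds $X$ in $\P^{n+4}$ as an arithmetically Gorenstein variety. Either $X$ is a GM variety, or $n=4$ and $X$ is {\sf trigonal}: the quadrics through $X$ contain a five-dimensional rational normal scroll of degree $4$, whose general ruling meets $X$ in a cubic.
\end{theo}

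\begin{proof}
The ring $R=\bigoplus H^0(X,mL)$ is Gorenstein. On a klt Fano variety with $-K\sim(\dim-2)L$ and $L$ Cartier, a general member of $|L|$ exists and is klt (\cite{Am}). Thus $n-2$ general members cut out a K3 surface $S$ with Du Val singularities. We use the results of \cite{SD} on $|L_S|$.

Assume that $|L_S|$ has base points. It then has a fixed curve $\Gamma_0$, of multiplicity 1 in all its members, and moving part $|6E|$, with $L\cdot E=1$. The image of $X$ is a variety of minimal degree 6 and dimension $n-1\le5$. It is a scroll in which any two rulings lie in a hyperplane. Let $F$ be the strict transform of a general ruling. As $X$ is smooth at the generic point of $\Gamma_0$, the multiplicity 1 property shows that $F\not\supset\Gamma_0$. Hence $L^{n-1}F=L\cdot E=1$, contradicting Lemma~\ref{pencil}.

So $|L|$ is free, and a general curve section $\Gamma$ is smooth of genus 6. Its canonical ring is the quotient of $R$ by a regular sequence of linear forms. If $\Gamma$ is hyperelliptic, $X$ is a double cover of a quintic scroll and carries a pencil of degree 2, again contradicting Lemma~\ref{pencil}. By Noether's theorem, $R$ is thus generated in degree 1. The space $V_6$ of quadrics through $X$ has dimension~6.

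\emph{Assume that $\Gamma$ is neither trigonal nor a plane quintic.}
It is then a GM curve (\cite[Proposition~2.12]{DK1}). Its quadrics have five linear syzygies, which are those of the five Pfaffians. They lift to five elements of $V_6\otimes R_1$. Contracting these with $[\phi]\in\P(V_6^\vee)$ gives five linear forms, which define a linear subspace $\Lambda_\phi\subset\P^{n+4}$.

A general $\P^5$ is contained in some $\Lambda_\phi$. Lying in a given hyperplane imposes six conditions on a $\P^5$, and $\phi$ depends on five parameters. Hence $\Lambda_\phi=\P^{n+4}$ for some $\phi$. The quadrics of $\Ker\phi$ lift the Pfaffians of $\Gamma$ together with all their syzygies, so they generate a Gorenstein ideal of codimension 3. By \cite{BE}, they are the Pfaffians of a skew-symmetric matrix of linear forms, and $X$ is a GM variety.

In the remaining cases, Petri's theorem shows that the quadrics through $X$ contain a variety $Y\supset X$ of dimension $n+1$ and minimal degree 4, with smooth general surface section.

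\emph{Assume that $\Gamma$ is a plane quintic.}
Then $Y=\P(1,1,1,2,\dots,2)$ is a cone over the Veronese surface, $L=\cO(2)$, and $X$ has an equation $f(x,y)$ of degree 5, where $x_0,x_1,x_2$ have degree 1. The affine hypersurface $\{f=0\}$ is a double cover of $\Spec R$, \'etale in codimension 1, so it is klt. The order of $f$ in $x$ is therefore at most 2. Being odd, it is 1.

Let $v$ be the order of vanishing along $\{x=0\}$ on this hypersurface. It induces a valuation on $X$ with $\ld(v)=2$. The graded ring of the $(x)$-adic filtration is a hypersurface of degree 5 and weight 1. By its Hilbert series, the asymptotic average of weight over degree is $(3-\frac15)/(n+1)$. Hence
\[
rS_L(v)\ge\frac{28(n-2)}{5(n+1)}>2,
\]
contradicting (K1).

\emph{Assume that $\Gamma$ is trigonal.}
Then $Y$ is a scroll, and its rulings cut on $X$ divisors $F$ of degree 3 with $L-F$ effective. Lemma~\ref{pencil} forces $n=4$.
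\end{proof}

\subsection{Trigonal fourfolds}
Let $X$ be trigonal. The scroll $Y$ is the image of the projective bundle associated with $\cE=\bigoplus_{i=0}^4\cO_{\P^1}(a_i)$, where $a_0\ge\dots\ge a_4\ge0$ and $\sum a_i=4$. We denote by $x_0,\dots,x_4$ the fiber coordinates, by $H$ the tautological class, and by $F$ a general fiber or its trace on $X$. The strict transform of $X$ has class $3H-2F$.

\begin{prop}\label{trigonal}
We have $(a_i)=(2,1,1,0,0)$. If $X$ is K-polystable, its equation can be written as
\begin{equation}\label{trig}
x_0\,q_0(x_3,x_4)+x_3\,q_1(x_1,x_2)+x_4\,q_2(x_1,x_2)=0,
\end{equation}
where the $q_i$ are quadratic forms with constant coefficients. In that case, $X$ is an isotrivial degeneration of a GM variety with an $\SL_2$-action that is nontrivial on $V_5$.
\end{prop}

\begin{proof}
We have $R_m=H^0(mH)/H^0((m-3)H+2F)$. The total order of vanishing along $F$ of an adapted basis of $R_m$ is therefore at least
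\[
\sum_{|\alpha|=m}\binom{a\cdot\alpha+1}2-\sum_{|\alpha|=m-3}\binom{a\cdot\alpha+3}2=\Bigl(32+3\sum a_i^2\Bigr)\frac{m^5}{240}+O(m^4),
\]
where $\alpha\in\Z_{\ge0}^5$. Hence $S_L(F)\ge(32+3\sum a_i^2)/100$, and (K1) gives $\sum a_i^2\le6$.

If $(a_i)=(1,1,1,1,0)$, a general hyperplane section of $X$ lies in $\P^1\times\P^3$, so it carries a line bundle of degree 3. Since $H^2(\cO)=0$, this bundle deforms to nearby smooth GM threefolds. This is impossible, as their Picard group is generated by a class of degree 10. So $(a_i)=(2,1,1,0,0)$, and $2S_L(F)=1$.

Assume that $X$ is K-polystable, so that $\Aut(X)$ is reductive. Write the Harder--Narasimhan factors of $\cE$ as $U_k\otimes\cO(k)$. The subgroup of $\Aut(X)$ acting trivially on all $\P(U_k)$ is normal, hence reductive. By (K1), each general $F$ is fixed pointwise by a one-parameter subgroup acting nontrivially on $\P^1$. This subgroup fixes the span of $F$ pointwise, so it acts trivially on the $\P(U_k)$.

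A reductive subgroup of $\PGL_2$ containing tori with infinitely many different fixed points is $\PGL_2$. We thus obtain an action of $\SL_2$ on $X$, standard on $\P^1$ and trivial on the $U_k$. The splitting of $\cE$ can be chosen equivariantly. The equation of $X$ is an invariant section of $(\Sym^3\cE)(-2)$, so it involves only the summands of degree 0. This gives \eqref{trig}.

Take as coordinates on $\P^8$ the entries of a $2\times2$ matrix $U$, those of a traceless $2\times2$ matrix $N$, and $x_3,x_4$, in such a way that, on the scroll,
\[
U=\binom{t_0}{t_1}(x_1\ \ x_2),\qquad N=x_0\binom{t_0}{t_1}(t_1\ \ {-t_0}).
\]
Let $M$ be the traceless matrix, linear in $x_3,x_4$, with $(x_1\ x_2)M\binom{x_2}{-x_1}=-x_3q_1-x_4q_2$. Consider the equations
\[
NU=\epsilon UM,\qquad\det N=\epsilon^2\det M,\qquad\det U=\epsilon q_0(x_3,x_4).
\]
For $\epsilon\ne0$, they define projectively equivalent schemes. These are of the form \eqref{gm}: the first five equations say that the operator $U\mapsto NU-\epsilon UM$, which is skew-symmetric for the form $\det$, kills $U$ and has zero Pfaffian. They are invariant under $(N,U)\mapsto(gNg^{-1},gU)$ for $g\in\SL_2$, and they imply
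\[
q_0N=UM\operatorname{adj}(U).
\]
For $\epsilon=0$, the quadrics define $Y$, and these cubics define $X$ in $Y$. The flat limit is a subscheme of $X$ of dimension at least 4, hence is $X$.
\end{proof}

\begin{coro}\label{divisor}
The trigonal locus $\mathfrak T\subset\stM_4$ is locally the zero set of one function. Its image in $\spM_4$ is closed of dimension at most $1$.
\end{coro}

\begin{proof}
On a small chart of $\stM_4$, choose a family of surface sections with Du Val singularities. It defines a map to the smooth moduli stack of such K3 surfaces, with very ample polarization of degree 10. The locus $\mathfrak T$ is the preimage of the locus of surfaces whose ideal is not generated by quadrics. By \cite{SD}, the latter is the Noether--Lefschetz divisor defined by the existence of a class $E$ with $(E^2,E\cdot L)=(0,3)$ or $(2,5)$.

The image of the closed substack $\mathfrak T$ is closed, and its points are represented by fourfolds \eqref{trig}. The K-semistable ones form an open subset of an irreducible family, whose general member can be written as $x_0x_3x_4+x_3x_1x_2+x_4(x_1^2+cx_1x_2+x_2^2)=0$, with $c\in\C$.
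\end{proof}

\section{GM data, Lagrangian data, and the CM line bundle}\label{sec4}

\subsection{The stack of GM data}
Fix $V_6=\C v_0\oplus V_5$, a trivialization of $\det V_5$, and $W$ of dimension $n+5$. The normalized GM data of \cite[Section~3.2]{DK2} on these spaces form the vector space
\[
\D=\Hom(W,\bw2V_5)\oplus\Sym^2W^\vee.
\]
The pair $(\mu,q)$ stands for the map $\mu\otimes v_0\colon W\to\bw2V_5\otimes(V_6/V_5)$ and the linear family of quadrics that takes $v_0$ to $q$ and $v\in V_5$ to $v\wedge\mu\wedge\mu$. The stack of GM data is $[\D/G]$, where
\[
G=(\GL(W)\times\GL(V_6,V_5))/\{(u^3,u)\mid u\in\Gm\}
\]
and $\GL(V_6,V_5)$ is the stabilizer of $V_5$. Let $\D^{\rm K}\subset\D^{\rm klt}\subset\D$ be the open subsets where $X_{\mu,q}$ is a K-semistable, respectively a klt, variety of dimension $n$.

\begin{lemm}\label{codim}
The complement of $\D^{\rm klt}$ has codimension at least $2$ in $\D$.
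\end{lemm}

\begin{proof}
Fix $[w]\in\P(W)$. Consider the data for which $[w]$ lies on $X_{\mu,q}$ but is not a smooth point of dimension $n$. Those with $\mu(w)\ne0$ form an irreducible set of codimension $3+1+(n+1)=n+5$, whose general member has a node at $[w]$. Those with $\mu(w)=0$ form a linear space of codimension $11\ge n+5$. When $n=6$, the tangent cone at $[w]$ of its general member is the cone over a smooth hyperplane section of $\Gr(2,V_5)$, so this singularity is klt.

Failing to be klt of dimension $n$ at $[w]$ thus imposes at least $n+6$ conditions, and $\dim\P(W)=n+4$.
\end{proof}

\begin{lemm}\label{open}
The smooth stack $[\D^{\rm K}/G]$ is open in the K-moduli stack, hence also in $\stM_n$.
\end{lemm}

\begin{proof}
Isomorphisms of normal polarized GM varieties correspond bijectively to isomorphisms of their data (\cite[Theorem~2.9]{DK1}), and the polarization is determined by $-K$. It remains to see that our morphism of stacks is smooth. The polarization and its sections extend to all deformations, so it is enough to show that $\D$ surjects onto the tangent space $\Hom(I,R)_0$ of the Hilbert scheme. Here $I=J+(q)$ and $J$ is the Pfaffian ideal.

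Let $R'=\C[W]/J$. This ring is Gorenstein and $J/J^2$ is a maximal Cohen--Macaulay $R'$-module (\cite{He}). Hence $\operatorname{Ext}^1_{R'}(J/J^2,R')=0$, and every homomorphism $J\to R=R'/(q)$ lifts to $R'$. Every first-order deformation of $R'$ comes from one of $\mu$ (\cite{BE,KMR}). Finally, the value of a homomorphism on $q$ is realized by deforming $q$.
\end{proof}

\subsection{From GM data to Lagrangian data}
Let $\D^\circ\subset\D$ be defined by $\Ker\mu\cap\Ker q=0$. Its complement has codimension at least 11. On $\D^\circ$, the construction of \cite[Section~4.1]{DK2} reads
\begin{equation}\label{lag}
0\to A\to\bw3V_5\oplus W\to W^\vee\to0,
\end{equation}
where $(\xi,w)$ maps to $\xi\wedge\mu(\cdot)+q(w,\cdot)$, and $A$ is mapped to $\bw3V_6$ by $(\xi,w)\mapsto\xi+v_0\wedge\mu(w)$. The condition defining $\D^\circ$ makes the first of these maps surjective and the second injective. The image is Lagrangian because $q$ is symmetric. We obtain a $G$-equivariant morphism $\mathfrak a$ from $\D^\circ$ to the fiber $\Lag_n'$ of $\Lag_n$ over $[V_5]$. This fiber is a Schubert variety, hence is normal.

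\begin{lemm}\label{descent}
The morphism $\mathfrak a$ is surjective. If $\dim(A\cap\bw3V_5)\le6-n$, its fiber over $A$ is one $\GL(W)$-orbit. For every $\PGL(V_6)$-linearized line bundle $\mathscr N$ on $\Lag_n$, we have
\[
H^0(\Lag_n,\mathscr N)^{\PGL(V_6)}=H^0(\D^\circ,\mathfrak a^*\mathscr N)^G.
\]
\end{lemm}

\begin{proof}
Set $k=\dim(A\cap\bw3V_5)$. Giving $A$ amounts to giving its image $W_0\subset\bw2V_5$, of dimension $10-k\le n+5$, and a quadratic form on $W_0$. Adding a nondegenerate quadratic space on which $\mu$ vanishes, we get a preimage of $A$.

For any preimage, set $K=\Ker\mu$. Then $W_0=\mu(K^\perp)$, so $\dim K+\dim(K\cap K^\perp)=n-5+k$. If this is at most 1, then $W=K\oplus K^\perp$, and the preimage is isomorphic to the one just constructed.

An invariant section on $\D^\circ$ thus descends to a rational section on $\Lag_n'$. It has no poles, since $\mathfrak a$ is surjective and $\Lag_n'$ is normal. Finally, $\Lag_n$ is the homogeneous bundle over $\P(V_6^\vee)$ with fiber $\Lag_n'$.
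\end{proof}

\subsection{The CM line bundle}
The CM line bundle $\lambda$ of a family $\pi\colon\cX\to B$ of Fano varieties has class $-\pi_*(-K_{\cX/B})^{n+1}$.

\begin{prop}\label{cm}
On $[\D^{\rm klt}/G]$, the $\Q$-line bundle $\lambda$ is given by a character of $G$, nontrivial on $\GL(W)$. On $\D^\circ$, this character defines a positive multiple of $\mathfrak a^*\cO(5,4n-8)$.
\end{prop}

\begin{proof}
By Lemma~\ref{codim}, equivariant line bundles on $\D^{\rm klt}$ are characters of $G$, and we may compute with rational equivariant Chern classes. Up to isogeny, we may assume that $\det V_6$ is trivial. Set $\gamma=c_1(W^\vee)$ and $h=c_1(V_6/V_5)$. The Chern roots $e_i$ of $V_5$ have sum $-h$.

On $\P(W)$, the map $\mu$ is a section of $\bw2V_5\otimes\cO(L+h)$. Set $z_i=e_i+(L+h)/2$. By the Pfaffian resolution, the locus $\mu\wedge\mu=0$ has class
\[
\tfrac13\Bigl(\bigl(\textstyle\sum z_i\bigr)^3-\sum z_i^3\Bigr)=5L^3+9hL^2+\cdots,
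\]
and its canonical class is $K_{\P(W)}+2\sum z_i=-nL+\gamma+3h$. On this locus, the equation $q$ takes values in $\cO(2L)\otimes\det V_6$. The universal family therefore satisfies
\[
K=-rL+\gamma+3h,\qquad\pi_*L^{n+1}=10\gamma+18h.
\]
By \eqref{lag}, we have $c_1(A^\vee)=2\gamma+6h$. Hence
\[
\lambda=r^n\bigl(10(n+1)(\gamma+3h)-r(10\gamma+18h)\bigr)=3r^n\bigl(5c_1(A^\vee)+4rh\bigr).\qedhere
\]
\end{proof}

\section{Description as a GIT quotient}\label{sec5}

Semistability on $\Lag_n$ now refers to $\cO(5,4n-8)$. Let $\D^{\rm ss}\subset\D^\circ$ be the set of GM data whose Lagrangian data set is semistable.

\begin{theo}\label{main}
Let $n\in\{4,5,6\}$.

{\rm(a)} There is an isomorphism $\spM_n\simeq\Lag_n\gq\PGL(V_6)$ that takes a GM variety to its Lagrangian data set, and the CM polarization to a positive multiple of the GIT polarization.

{\rm(b)} The scheme $X_{\mu,q}$ is a K-semistable Fano variety of dimension $n$ if and only if $(\mu,q)\in\D^{\rm ss}$.

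{\rm(c)} For $n\in\{5,6\}$, we have $\stM_n\simeq[\D^{\rm ss}/G]$, and this is a smooth connected component of the K-moduli stack. For $n=4$, the stack $[\D^{\rm ss}/G]$ is the complement of $\mathfrak T$ in $\stM_4$, and it surjects onto $\spM_4$.
\end{theo}

\begin{proof}
By Theorem~\ref{classif} and Lemma~\ref{open}, we have $[\D^{\rm K}/G]=\stM_n\smallsetminus\mathfrak T$, where $\mathfrak T=\varnothing$ for $n\ge5$. We extend $\lambda$ to $\D$ by its character, and take $m>0$ sufficiently divisible.

\emph{Step 1. Restriction gives $H^0(\stM_n,\lambda^m)=H^0(\D^{\rm K},\lambda^m)^G$.}
Only surjectivity for $n=4$ needs a proof. A section defined off $\mathfrak T$ descends to the complement of the image of $\mathfrak T$ in $\spM_4$. By Corollary~\ref{divisor} and normality, it extends to $\spM_4$.

\emph{Step 2. Every such section $\sigma$ extends to $\D$ and vanishes on $\D^{\rm klt}\smallsetminus\D^{\rm K}$.}
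Take a curve germ in $\D^{\rm klt}$ whose general point lies in $\D^{\rm K}$. By (K3), after a finite base change, the family over the punctured germ also has a limit in $\stM_n$, and $\sigma$ is regular for the CM bundle of this second family. By Proposition~\ref{minimal}, $\sigma$ is regular along the original germ, and vanishes at its center if the center is not in $\D^{\rm K}$. So $\sigma$ has no polar divisor in $\D^{\rm klt}$, and it extends to $\D$ by Lemma~\ref{codim}.

With Lemma~\ref{descent} and Proposition~\ref{cm}, these two steps identify a section ring of $\lambda$ on $\spM_n$ with a ring of invariants of $\cO(5,4n-8)$ on $\Lag_n$. Since $\lambda$ is ample on $\spM_n$, this proves (a).

\emph{Step 3. We have $\D^{\rm K}=\D^{\rm ss}$.}
A point outside $\D^\circ$ is fixed by a one-parameter subgroup of $\GL(W)$ with nontrivial determinant, so all the sections $\sigma$ vanish there. Hence $\D^{\rm ss}$ is the union of the affine open sets $\D_\sigma=\{\sigma\ne0\}$. It contains $\D^{\rm K}$ because $\lambda$ is ample on $\spM_n$. By Step~2 and Lemma~\ref{codim}, the complement of $\D^{\rm K}_\sigma:=\D^{\rm K}\cap\D_\sigma$ in $\D_\sigma$ has codimension at least 2.

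The morphism $\D^{\rm K}\to\stM_n$ is affine: it is a $G$-torsor followed by an open immersion, which is affine by Corollary~\ref{divisor}. Pushforward of quasicoherent sheaves to the good moduli space is exact, and $\{\sigma\ne0\}\subset\spM_n$ is affine. By Serre's criterion, $\D^{\rm K}_\sigma$ is affine. Its complement in $\D_\sigma$ thus has pure codimension 1, so it is empty.

This proves (b). Part (c) follows from it, from Lemma~\ref{open}, and from the surjectivity of $\mathfrak a$.
\end{proof}

\section{Application to smooth GM varieties}\label{sec6}

By \cite[Theorem~3.16]{DK1} and \cite[Theorem~5.15]{DK2}, the space $\mathbf M_n^{\rm GM}$ is the quotient of the set of pairs $(A,V_5)\in\Lag_n$ such that $A$ has no decomposable vectors and $\dim(A\cap\bw3V_5)\le6-n$. We check that these pairs remain stable for our linearization.

\begin{prop}\label{stable}
Assume that $A$ has no decomposable vectors. The pair $(A,V_5)$ is stable for $\cO(1,t)$ if $0<t<12/5$. It is also stable for $t=12/5$ if $\dim(A\cap\bw3V_5)\le1$, and for $0<t<6$ if $A\cap\bw3V_5=0$.
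\end{prop}

\begin{proof}
Take a nontrivial one-parameter subgroup with weights $a_1\ge\dots\ge a_6$, of sum 0, on a basis $(e_i)$. It defines decreasing filtrations on $V_6$ and $\bw3V_6$. Write $\wt$ for the sum of the induced weights on a subspace. We must prove $\wt(A)+t\wt(V_5)<0$, and we have $\wt(V_5)\le-a_6$.

Set $a_{ijk}=a_i+a_j+a_k$, call $i+j+k-6$ the level of the triple, and let $M_d$ be the largest weight of level $d$. Let $\beta_0\ge\dots\ge\beta_9$ be the weights of $\bw3V_6/A$. The Schubert varieties of dimension $d$ in $\Gr(3,V_6)$ miss $\P(A)$, so $\beta_d\ge M_d$. As $A$ is Lagrangian, its weights are the $-\beta_d$, and the $\pm\beta_d$ are the twenty numbers $a_{ijk}$. Writing $x^+=\max(x,0)$, we obtain
\begin{equation}\label{hm}
-\wt(A)=2\sum\beta_d^+-\sum a_{ijk}^+\ge2\sum M_d^+-\sum a_{ijk}^+.
\end{equation}

The triples of levels 0 to 4 are
\[
123;\quad124;\quad125,134;\quad126,135,234;\quad136,145,235.
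\]
In each of these levels, $M_d\ge0$ and the sum of two weights is nonnegative, so at most one weight is negative. Level $9-d$ has the opposite weights. The right side of \eqref{hm} therefore equals
\[
2(M_0+\dots+M_4)-(8a_1+6a_2+6a_3+4a_4+4a_5+2a_6).
\]
Using
\[
5M_2\ge2a_{125}+3a_{134},\quad5M_3\ge4a_{135}+a_{234},\quad5M_4\ge2a_{145}+3a_{235},
\]
we find $\wt(A)\le\frac{12}5a_6$. Since $a_6<0$, the first assertion follows.

If $\wt(A)+\frac{12}5\wt(V_5)=0$, all these inequalities are equalities. Then $a_1-a_2=\dots=a_4-a_5=:\delta\le a_5-a_6$, so $a_5>a_6$ and $V_5=\langle e_1,\dots,e_5\rangle$. Moreover, $\beta_d^+=M_d^+$ for all $d$. If $\delta>0$, then $\beta_4<M_3$, while six basis vectors of $\bw3V_5$ have weight at least $M_3$. If $\delta=0$, then $\beta_7\le0$, while all ten have positive weight. In both cases, $\dim(A\cap\bw3V_5)\ge2$.

Finally, if $A\cap\bw3V_5=0$, the determinant of $A\to\bw3V_6/\bw3V_5$ is an invariant section of $\cO(1,6)$ that does not vanish at $(A,V_5)$. Hence $\wt(A)+6\wt(V_5)\le0$. Together with $\wt(A)<0$, this gives the last assertion.
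\end{proof}

\begin{coro}
For $n\in\{4,5,6\}$, the space $\mathbf M^{\rm GM}_n$ is a dense open subset of $\spM_n$, and its points are K-stable.
\end{coro}

\begin{proof}
The first assertion follows from Theorem~\ref{main} and Proposition~\ref{stable}, with $t=8/5$, $12/5$, and $16/5$.

Let $X$ be a smooth GM variety. A K-semistable GM variety with the same image in $\spM_n$ has its Lagrangian data set in the same stable orbit, so it is isomorphic to $X$ by Lemma~\ref{descent}. Since $\Aut(X)$ is finite (\cite[Proposition~3.21]{DK1}), the last part of Proposition~\ref{trigonal} shows that the K-polystable degeneration of $X$ is not trigonal. It is therefore $X$, which is K-stable.
\end{proof}

The K-stability of smooth GM varieties is asked for in \cite[Problem~11]{XZ3}.

\appendix
\section{Minimization of the CM degree}

The principle that K-semistable fibers minimize the CM degree was conjectured by Odaka. For Fano varieties, it is to our knowledge due to Blum and Xu; see \cite{Hat} for a discussion. We prove the form that we need.

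\begin{prop}\label{minimal}
Let $\cX$ and $\cX'$ be $\Q$-Gorenstein families of klt Fano varieties over a smooth curve germ $(B,0)$, identified over $B\smallsetminus0$. If $\cX_0$ is K-semistable, the induced identification of CM bundles extends to a morphism $\lambda(\cX)\to\lambda(\cX')$. This morphism vanishes at $0$ if $\cX'_0$ is not K-semistable.
\end{prop}

\begin{proof}
Let $t$ be a coordinate on $B$. For $m$ divisible, choose an $\cO_B$-basis $s_1,\dots,s_{N_m}$ of $H^0(\cX,-mK_{\cX/B})$ such that the $t^{-k_i}s_i$ form a basis of the corresponding module for $\cX'$. The order at 0 of $\lambda(\cX)\to\lambda(\cX')$ is a positive multiple of $-\lim\sum k_i/(mN_m)$.

Let $v$ be the order of vanishing along $\cX'_0$, and let $a\ge0$ be its log discrepancy for $(\cX,\cX_0)$. Then $k_i=v(\dv_\cX(s_i))-ma$. Set $\Delta=\sum\dv_\cX(s_i)/(mN_m)$. Its restriction to $\cX_0$ is a divisor of basis type, so its lc threshold is at least $\delta_m(\cX_0)$, and $\lim\delta_m(\cX_0)\ge1$ by \cite{BJ}. Inversion of adjunction gives $a\ge\delta_m(\cX_0)v(\Delta)$. The limit of $\sum k_i/(mN_m)=v(\Delta)-a$ is thus nonpositive. This proves the first assertion.

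If $\cX'_0$ is not K-semistable, it has a special test configuration with negative Futaki invariant. It is induced by a one-parameter subgroup $\rho$ in a pluri-anticanonical embedding, and this embedding extends to $\cX'$. For $N\gg0$, the arc $u\mapsto\rho(u)\cdot\cX'_{u^N}$ in the Hilbert scheme tends to the central fiber of the test configuration. It defines a third $\Q$-Gorenstein family $\cX''$ of klt Fano varieties, over the base change $t=u^N$.

The CM bundle is a rational combination of Pl\"ucker bundles. For $N\gg0$, the order of $\lambda(\cX')\to\lambda(\cX'')$ is therefore its weight for $\rho$, which is a positive multiple of the Futaki invariant and so is negative. By the first assertion, $\lambda(\cX)\to\lambda(\cX'')$ is regular. Hence $\lambda(\cX)\to\lambda(\cX')$ has positive order.
\end{proof}

\end{document}
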